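\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title[Uniqueness and convexity of waves of maximal height]
{Uniqueness and convexity of waves of maximal height for nonlocal equations with homogeneous symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A02, 35B10, 35B32, 35C07, 35Q53}
\keywords{Highest wave; uniqueness; convexity; fractional KdV equation; Burgers--Hilbert equation}

\begin{document}

\begin{abstract}
We classify the bounded, even, periodic traveling waves with one crest per period for the fractional Korteweg--de Vries equation with symbol $|k|^{-r}$, for every $r\geq1$. They form a single arc, parametrized by the difference between the wave speed and the crest elevation, and the arc is analytic in its interior. It ends at the only highest wave in this class, which is strictly convex between consecutive crests. The case $r=1$ shows that the main bifurcation branch of the Burgers--Hilbert equation ends in a unique, convex, cusped wave. The proofs use no computer assistance.
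\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the uniqueness and the shape of periodic traveling waves of the fractional Korteweg--de Vries equation
\begin{equation}\label{eq:fkdv}
\eta_t+L_r\eta_x+\eta\eta_x=0,\qquad r\geq1,
\end{equation}
where $L_re^{ikx}=|k|^{-r}e^{ikx}$ for $k\neq0$ and $L_r1=0$. A $2\pi$-periodic wave $\eta=\phi(x-\mu t)$ of zero mean satisfies
\begin{equation}\label{eq:steady}
-\mu\phi+L_r\phi+\frac12\phi^2=\frac1{4\pi}\int_{-\pi}^{\pi}\phi^2\,dx .
\end{equation}
We call a solution $(\phi,\mu)$, $\mu\in\R$, a \emph{single-crest wave} if $\phi$ is bounded, even, of zero mean, not a.e.\ zero, and nonincreasing on $(0,\pi)$. It is a \emph{highest wave} if in addition $\phi(0)=\mu$.

\medskip

The study of highest waves goes back to two conjectures of Stokes on the extreme water wave. The first, that its crest is a corner of $120^\circ$, was proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov. The second concerns convexity between the crests, and a convex extreme wave was constructed by Plotnikov and Toland \cite{PT}. For the Whitham equation, Ehrnstr\"om and Wahl\'en \cite{EW} obtained a highest wave by global bifurcation and conjectured that it is convex. Enciso, G\'omez-Serrano and Vergara \cite{EGV} constructed a convex highest wave of that equation with computer assistance, and have also announced a uniqueness result for it.

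For \eqref{eq:fkdv} with $r>1$, Bruell and Dhara \cite{BD} constructed a global branch of smooth single-crest waves. They proved that, along subsequences, it approaches highest waves which are exactly Lipschitz at the crest. Highest waves for $0<r<1$ were found by Hildrum and Xue \cite{HX} and by Dahne \cite{D}, and inhomogeneous symbols are treated in \cite{Le,O}. For $r=1$, the Burgers--Hilbert equation, Hunter \cite{H} suggested that the branch ends in a highest wave. Dahne and G\'omez-Serrano \cite{DG} constructed a cusped wave of that equation by a computer-assisted fixed point argument, which does not connect it to the branch. Precise asymptotics at a cusp are the subject of \cite{EMV,Li}.

\medskip

These results leave open whether \eqref{eq:steady} has only one highest wave, whether that wave is convex, whether the branch converges, and whether there are single-crest waves off the branch. To our knowledge the answers were known only for $r=2$. This is the reduced Ostrovsky equation, for which \eqref{eq:steady} becomes an ordinary differential equation; see Geyer and Pelinovsky \cite{GP1,GP2}. We answer all four questions for every $r\geq1$.

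\subsection{Main result and outline}

\begin{theo}[Main theorem]\label{thm:main}
Let $r\geq1$. Every single-crest wave is continuous and satisfies $0\leq\mu-\phi(0)<1$. For each $a\in[0,1)$ there is exactly one single-crest wave $(\phi_a,\mu_a)$ with
\[
\mu_a-\phi_a(0)=a .
\]
In particular, the highest wave $(\phi_0,\mu_0)$ is unique. Moreover:
\begin{itemize}
\item[(i)] The map $a\mapsto(\phi_a,\mu_a)$ is continuous from $[0,1)$ to $C(\T)\times\R$ and tends to $(0,1)$ as $a\to1$. On $(0,1)$ it is real analytic with values in $H^n(\T)\times\R$, for every $n$. Each point with $0<a<1$ has a neighborhood in $C(\T)\times\R$ in which all even, zero-mean solutions of \eqref{eq:steady}, monotone or not, lie on this arc.
\item[(ii)] The highest wave is smooth on $(0,2\pi)$, and $\phi_0''>0$ there.
\item[(iii)] The limit $\kappa_r=\lim_{x\to0}(\mu_0-\phi_0(x))/|x|$ exists. If $r>1$, the crest is a corner, with $0<\kappa_r\leq\frac4\pi\sum_{j\geq0}(2j+1)^{-r}$. If $r=1$, it is a cusp: $\kappa_1=\infty$.
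\end{itemize}
\end{theo}

The scaling $(\phi,\mu)\mapsto(k^{-r}\phi(k\,\cdot),k^{-r}\mu)$ gives the same classification for the period $2\pi/k$. Thus the $k$-th branch of \cite[Theorem 1.1]{BD} traces out the rescaled arc, and it converges to the unique highest wave without passing to a subsequence. We make no claim for $r<1$, and we do not classify waves that are not even or have several crests per minimal period.

The proof has three new ingredients. The first is an a priori inequality: for every smooth single-crest wave, the third derivative of $(\mu-\phi)^2$ is nonpositive on $(0,\pi)$. The second is a weighted Poincar\'e inequality, which shows that the linearized equation at fixed $a$ is always invertible. The third is an integral inequality by which a strictly convex highest wave excludes all others.

We borrow from \cite{EW,BD} the use of the positivity of $L_r$ on odd functions, and from \cite{EGV,DG} the elimination of the wave speed. The identity \eqref{eq:Q} is a ground state representation, compare \cite{FS}. Deducing uniqueness from nondegeneracy by continuation is a known strategy, used for instance by Frank and Lenzmann \cite{FL}.

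\medskip

Section \ref{S:setting} fixes the notation, and Section \ref{S:kernel} contains the kernel estimates. The a priori inequality is proved in Section \ref{S:apriori} and the nondegeneracy in Section \ref{S:nondeg}. In Section \ref{S:global} we construct the arc and prove Theorem \ref{thm:main}. Section \ref{S:BH} specializes to the Burgers--Hilbert equation.

\section{Setting and conventions}\label{S:setting}

Let $\T=\R/2\pi\Z$. Functions that agree almost everywhere are identified, and we use the continuous representative when there is one. Integrals without limits are taken over $(0,\pi)$. We write $f\lesssim g$ if $f\leq Cg$ for some constant $C>0$, and $f_+=\max\{f,0\}$. Unless stated otherwise, $r\geq1$ is fixed.

The substitution $u=\mu-\phi$ turns \eqref{eq:steady} into
\begin{equation}\label{eq:u}
\tfrac12u^2-L_ru=\text{const}.
\end{equation}
Conversely, a solution of \eqref{eq:u} determines a zero-mean solution of \eqref{eq:steady}, with $\mu$ the mean of $u$. A \emph{profile} is a bounded, even, nonconstant solution of \eqref{eq:u} on $\T$ which is nondecreasing on $(0,\pi)$. Profiles correspond bijectively to single-crest waves. For a profile we always write
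\[
F=\tfrac12u^2,\qquad v=u',\qquad w=F',\qquad E=F-F(0).
\]

We shall use a classical lemma of Hardy several times.

\begin{lem}\label{lem:hardy}
Let $f\in L^1(0,\pi)$ satisfy $\int_0^xf\geq0$ for all $x\in(0,\pi]$. If $\psi\geq0$ is nonincreasing and $\psi f$ is integrable, then $\int\psi f\geq0$.
\end{lem}

\begin{proof}
We have $\int\psi f=\int_0^\infty\big(\int_{\{\psi>s\}}f\big)\,ds$, and each nonempty set $\{\psi>s\}$ is an interval starting at $0$.
\end{proof}

\section{The Fourier multiplier on odd functions}\label{S:kernel}

For $s>0$ the Poisson kernel gives
\[
\frac2\pi\sum_{k\geq1}e^{-ks}\sin kx\sin ky=\frac{\sinh s\,\sin x\sin y}{\pi\,\Delta_s(x,y)},
\]
where $\Delta_s(x,y)=(\cosh s-\cos(x-y))(\cosh s-\cos(x+y))$. The integral of this expression over $x\in(0,\pi)$ is $O(e^{-s})$, uniformly in $y$. Recall that $k^{-r}=\Gamma(r)^{-1}\int_0^\infty s^{r-1}e^{-ks}\,ds$. Hence, for every $r>0$, the operator $L_r$ acts on odd integrable functions and odd finite measures as the integral operator on $(0,\pi)$ with the symmetric kernel
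\begin{equation}\label{eq:G}
G_r(x,y)=\frac{\sin x\sin y}{\pi\Gamma(r)}\int_0^\infty\frac{s^{r-1}\sinh s}{\Delta_s(x,y)}\,ds\ \gtrsim\ \sin x\sin y .
\end{equation}
This operator is bounded on every $L^p(0,\pi)$ and preserves nonnegativity. We let $L_0$ be the identity on odd functions. Set
\[
\gamma(y)=\frac1{\pi\Gamma(r)}\int_0^\infty\frac{s^{r-1}\sinh s}{(\cosh s-\cos y)^2}\,ds,\qquad 0<y\leq\pi .
\]
The function $\gamma$ is positive and decreasing.

\begin{lem}\label{lem:kernel}
Let $r\geq1$ and $x,y\in(0,\pi)$. Then
\begin{itemize}
\item[a)] $G_r(x,y)\geq\frac34\gamma(\max\{x,y\})\sin x\sin y$;
\item[b)] $\int_0^x\gamma(y)\sin^2y\,dy\leq4\gamma(x)\int_0^x\sin^2y\,dy$.
\end{itemize}
\end{lem}

\begin{proof}
a) Let $x\leq y$, and put $\alpha=1-\cos x$, $\beta=1-\cos y$, $\delta=\cosh s-1$. As $\alpha\leq\beta$,
\[
\Delta_s(x,y)=(\delta+\beta)^2+\alpha(2\delta\cos y+\alpha-2\beta)
\leq(\delta+\beta)^2+\beta(2\delta-\beta)_+\leq\tfrac43(\delta+\beta)^2 .
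\]
The last step holds because $(\delta+\beta)^2-3\beta(2\delta-\beta)=(\delta-2\beta)^2$.

b) The function $(1-\cos y)\gamma(y)$ is nondecreasing. Indeed, it equals $1/\pi$ if $r=1$, while for $r>1$ an integration by parts gives
\[
(1-\cos y)\gamma(y)=\frac1{\pi\Gamma(r-1)}\int_0^\infty s^{r-2}\,\frac{1-\cos y}{\cosh s-\cos y}\,ds .
\]
So the left side of b) is at most $\gamma(x)(1-\cos x)(x+\sin x)$. Finally,
\[
4\int_0^x\sin^2y\,dy-(1-\cos x)(x+\sin x)=(1+\cos x)(x-\sin x)\geq0 .\qedhere
\]
\end{proof}

On monotone functions, the lower bound a) can be reversed up to a constant.

\begin{prop}\label{prop:sphere}
Let $r\geq1$, and let $z\geq0$ be bounded and nonincreasing on $(0,\pi)$. Define
\[
Z(x)=\frac1{\sin x}\int G_r(x,y)z(y)\sin y\,dy,\qquad
\widetilde Z(x)=\int\gamma(\max\{x,y\})z(y)\sin^2y\,dy .
\]
Then $Z$ is nonincreasing, $Z\leq\widetilde Z(0)<\infty$, and $Z\leq4\widetilde Z$.
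\end{prop}

\begin{proof}
Fix a pole $o$ of the unit sphere $\mathbb S^3$. If $k\geq0$ and $\int k\sin^2y\,dy<\infty$, put
\[
(k\star z)(x)=\frac1{4\pi}\int_{\mathbb S^3}k(\dist(p,q))\,z(\dist(o,q))\,dq,\qquad \dist(o,p)=x\in[0,\pi].
\]
In polar coordinates with $y=\dist(o,q)$ we have $\cos\dist(p,q)=\cos x\cos y+\xi\sin x\sin y$, and $dq/4\pi$ becomes $\frac12\sin^2y\,dy\,d\xi$ with $\xi\in(-1,1)$. Since
\[
\frac12\int_{-1}^1\frac{d\xi}{(\cosh s-\cos x\cos y-\xi\sin x\sin y)^2}=\frac1{\Delta_s(x,y)},
\]
we obtain $Z=\gamma\star z$.

If $k$ is nonincreasing, so is $k\star z$, by the usual reflection argument (compare \cite{BT}). Namely, take $p,p'$ on one meridian at distances $x<x'$ from $o$, and let $R$ be the reflection exchanging them. The hemisphere $H$ of points closer to $p$ than to $p'$ contains $p$ and $o$. The difference $(k\star z)(x)-(k\star z)(x')$ equals
\[
\frac1{4\pi}\int_H\big[k(\dist(p,q))-k(\dist(p,Rq))\big]\big[z(\dist(o,q))-z(\dist(o,Rq))\big]\,dq ,
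\]
and both brackets are nonnegative. As $(\gamma\star z)(0)=\widetilde Z(0)$ is finite by Lemma \ref{lem:kernel} b), the first two claims follow.

Now fix $x$, and split $\gamma$ into the nonincreasing functions $\gamma_1=\min\{\gamma,\gamma(x)\}$ and $\gamma_2=(\gamma-\gamma(x))_+$. First,
\[
(\gamma_1\star z)(x)\leq(\gamma_1\star z)(0)=\widetilde Z(x).
\]
Next, let $\sigma=\int_0^x\sin^2y\,dy$ and $\Lambda=\int\gamma_2\sin^2y\,dy$. Lemma \ref{lem:kernel} b) gives $\Lambda\leq3\gamma(x)\sigma$. The function $\chi=\gamma_2\star\mathbf 1_{(0,x)}$ satisfies $0\leq\chi\leq\Lambda$ and $\int\chi\sin^2y\,dy=\Lambda\sigma$. Since $\gamma_2\star z$ and $z$ are nonincreasing,
\[
\sigma\,(\gamma_2\star z)(x)\leq\int_0^x(\gamma_2\star z)\sin^2y\,dy=\int z\chi\sin^2y\,dy\leq\Lambda\int_0^xz\sin^2y\,dy\leq3\sigma\widetilde Z(x).
\]
Adding the two estimates yields $Z(x)\leq4\widetilde Z(x)$.
\end{proof}

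\section{A priori properties of single-crest waves}\label{S:apriori}

We begin with regularity and compactness. For $r>1$, results of this kind are in \cite[Section 4]{BD}.

\begin{lem}\label{lem:basic}
Every profile $u$ is nonnegative, absolutely continuous, and smooth on the set $\{u>0\}$, which contains $\T\setminus\{0\}$. We have $w\in L^4(\T)$,
\begin{equation}\label{eq:uv}
w(x)=u(x)v(x)=\int G_r(x,y)v(y)\,dy\ \gtrsim\ \sin x\qquad\text{for a.e. }x\in(0,\pi),
\end{equation}
and $u(0)<1<u(\pi)$. The set $\mathcal S$ of all profiles is bounded in $C^{3/8}(\T)$, and $\mathcal S\cup\{1\}$ is compact in $C(\T)$.
\end{lem}

\begin{proof}
Up to sign, $\partial_xL_1$ is the Hilbert transform. Since $w=L_{r-1}\partial_xL_1u$, the theorem of M.~Riesz gives $\|w\|_{L^4}\leq C_r\|u\|_\infty$. The derivative of $u$ is an odd finite measure, nonnegative and nonzero on $(0,\pi)$. Hence $w\gtrsim\sin x$ by \eqref{eq:G}, and $|u|=\sqrt{2F}$ is strictly increasing on $(0,\pi)$. Because $u$ is nondecreasing, this forces $u\geq0$. So $u=\sqrt{2F}$ is continuous and monotone on $[0,\pi]$, and it is positive and locally absolutely continuous on $(0,\pi]$. It is therefore absolutely continuous, and \eqref{eq:uv} follows.

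The operator $L_r$ maps $H^n$ to $H^{n+1}$, and its convolution kernel is smooth away from the origin. A local bootstrap in \eqref{eq:u} thus shows that $u$ is smooth where it is positive.

Testing \eqref{eq:uv} with $\sin x$ gives $\int(u-1)v\sin x\,dx=0$, whence $u(0)<1<u(\pi)$. Consequently $u(\pi)^2\leq1+2\int w\leq1+C_r'u(\pi)$, which bounds $\|u\|_\infty$ in terms of $r$. So $F$ is uniformly bounded in $W^{1,4}\subset C^{3/4}$, and $u$ in $C^{3/8}$. A uniform limit of profiles is an even solution of \eqref{eq:u}, nondecreasing on $(0,\pi)$, with $u(0)\leq1\leq u(\pi)$. It is thus a profile or the constant $1$.
\end{proof}

A profile with $u(0)>0$ will be called \emph{smooth}. For such a profile $v$ and $w$ are positive on $(0,\pi)$, with simple zeros at $0$ and $\pi$. We introduce the measure and the operator
\[
dm=vw\,dx,\qquad Pf(x)=\frac1{w(x)}\int G_r(x,y)v(y)f(y)\,dy,
\]
and denote the inner product of $L^2(m)$ by $\langle\cdot,\cdot\rangle$. Since $w/v=u$, the map $f\mapsto vf$ is an isomorphism from $L^2(m)$ onto $L^2(0,\pi)$. The symbol of $L_r$ is nonnegative, so $P$ is bounded, self-adjoint and nonnegative. By \eqref{eq:uv},
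\begin{equation}\label{eq:Q}
Q(f):=\langle(I-P)f,f\rangle=\iint_{x<y}G_r(x,y)\,(f(x)-f(y))^2\,v(x)v(y)\,dx\,dy .
\end{equation}
Hence $0\leq P\leq I$, and the kernel of $I-P$ consists of the constants.

\begin{lem}\label{lem:z}
For a smooth profile, $z=v/\sin x$ is nonincreasing on $(0,\pi)$.
\end{lem}

\begin{proof}
Let $z_n=zP^n(1/z)$. Then $z_0=1$ and
\[
z_{n+1}(x)=\frac1{u(x)\sin x}\int G_r(x,y)z_n(y)\sin y\,dy .
\]
By Proposition \ref{prop:sphere} and the monotonicity of $u$, each $z_n$ is nonnegative, bounded and nonincreasing. By the spectral theorem, $P^n(1/z)$ converges in $L^2(m)$ to the $m$-mean of $1/z$. So a subsequence of $(z_n)$ converges a.e.\ to a positive multiple of $z$.
\end{proof}

Our next aim is to prove that $w$ is concave. The key is that an inequality $w''\leq Cw$ improves itself.

\begin{lem}\label{lem:improve}
Let $u$ be a smooth profile and $\lambda>0$. If $w''\leq4\lambda^2w$ on $[0,\pi]$, then $W=L_1v$ satisfies $W''\leq3\lambda^2W$ on $[0,\pi]$.
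\end{lem}

\begin{proof}
Fix $x\in(0,\pi)$, regard $u$ as a function on $\R$, and put
\[
D(t)=u(x+t)-u(x-t),\qquad S(t)=\frac{\sinh\lambda t}{\lambda}.
\]
As one checks on each Fourier mode,
\begin{equation}\label{eq:W}
W(x)=\frac1\pi\int_0^\infty\frac{D(t)}t\,dt,\qquad
W''(x)=\frac2\pi\int_0^\infty\Big(\frac{D(t)}{t^3}-\frac{D'(0)}{t^2}\Big)dt ,
\end{equation}
the first integral being improper at infinity.

\smallskip
\emph{Step 1: comparison with an osculating function.}
Let $\Phi$ be the solution of $\Phi'''=4\lambda^2\Phi'$ on $\R$ which agrees with $F$ to second order at $x$. For $y\in[0,\pi]$,
\[
(F-\Phi)'(y)=\int_x^y\frac{\sinh2\lambda(y-s)}{2\lambda}\,(w''-4\lambda^2w)(s)\,ds\leq0 .
\]
Hence $\Phi'>0$ on $(0,\pi)$, $\Phi\leq F$ on $[0,x]$, and $\Phi\geq F$ on $[x,\pi]$. Let $U=\sqrt{2\Phi}$ on the component of $\{\Phi>0\}$ containing $x$, and $U=0$ elsewhere. The difference $g=u-U$ is nonnegative on $[0,x]$ and nonpositive on $[x,\pi]$. It is $O(|y-x|^3)$ near $x$ and $O(e^{\lambda|y|})$ at infinity. With $k(y)=S(|y-x|)^{-3}$, the product $kg$ is therefore integrable on $\R$. We claim that
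\begin{equation}\label{eq:comp}
\int_x^\infty kg\,dy\leq\int_{-\infty}^xkg\,dy .
\end{equation}
Being a nontrivial combination of $e^{\pm2\lambda y}$, the function $\Phi'$ has at most one zero. So it is positive on $(-\infty,\pi)$ or on $(0,\infty)$. Note also that
\begin{equation}\label{eq:refl}
\Phi(c+t)-\Phi(c-t)=\lambda^{-1}\Phi'(c)\sinh2\lambda t\geq0\qquad\text{for }c\in\{0,\pi\},\ t\geq0 .
\end{equation}

Suppose that $\Phi'>0$ on $(-\infty,\pi)$. For $y<0$ we have $U(y)\leq U(0)\leq u(0)\leq u(y)$, so $g\geq0$ on $(-\infty,x]$. For $y\leq\pi$, \eqref{eq:refl} gives $U(2\pi-y)\geq U(y)$, that is, $g(2\pi-y)\leq g(y)$. In particular $g\leq0$ on $[x,2\pi-x]$. Since $k(2\pi-y)\leq k(y)$ for $y<x$,
\[
\int_x^\infty kg\,dy\leq\int_{2\pi-x}^\infty kg\,dy\leq\int_{-\infty}^xk(2\pi-y)g(y)\,dy\leq\int_{-\infty}^xkg\,dy .
\]
Suppose instead that $\Phi'>0$ on $(0,\infty)$. For $y>\pi$ we have $U(y)\geq U(\pi)\geq u(\pi)\geq u(y)$, so $g\leq0$ on $[x,\infty)$. For $y\geq0$, \eqref{eq:refl} gives $g(-y)\geq g(y)$. In particular $g\geq0$ on $[-x,x]$. Since $k(-y)\leq k(y)$ for $y>x$,
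\[
\int_{-\infty}^xkg\,dy\geq\int_{-\infty}^{-x}kg\,dy\geq\int_x^\infty k(-y)g(y)\,dy\geq\int_x^\infty kg\,dy .
\]
This proves \eqref{eq:comp}.

\smallskip
\emph{Step 2: an explicit integral.}
The functions $S'^2$, $SS'$ and $S^2$ span the solution space of $\Phi'''=4\lambda^2\Phi'$. With $p=u'(x)/u(x)>0$, there is thus $b\in\R$ such that
\[
2\Phi(x\pm t)=u(x)^2\big[(S'(t)\pm pS(t))^2+bS(t)^2\big].
\]
Let $R(\xi)=\sqrt{\xi^2+b}$ on the component of $\{\xi^2+b>0\}$ that is unbounded above, and $R=0$ elsewhere. As $t$ runs through $(0,\infty)$, the variable $\sigma=S'/S$ decreases from $\infty$ to $\lambda$, and $d\sigma=-S^{-2}dt$. Moreover $U(x\pm t)=u(x)S(t)R(\sigma\pm p)$ and $D'(0)=2pu(x)$. Using \eqref{eq:comp}, and then $R(\xi)=\xi+O(1/\xi)$ as $\xi\to\infty$, we find
\begin{align*}
\int_0^\infty\Big(\frac D{S^3}-\frac{D'(0)}{S^2}\Big)dt
&\leq u(x)\int_\lambda^\infty\big(R(\sigma+p)-R(\sigma-p)-2p\big)\,d\sigma\\
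&=u(x)\Big(2p\lambda-\int_{\lambda-p}^{\lambda+p}R(\xi)\,d\xi\Big)\leq\lambda D'(0).
\end{align*}
Since $\int_0^\infty(t^{-2}-S^{-2})\,dt=\lambda$, this means that
\begin{equation}\label{eq:model}
\int_0^\infty\Big(\frac D{S^3}-\frac{D'(0)}{t^2}\Big)dt\leq0 .
\end{equation}

\smallskip
\emph{Step 3: conclusion.}
By \eqref{eq:W} and \eqref{eq:model},
\[
\frac\pi2\big(3\lambda^2W-W''\big)(x)\geq\int_0^\infty D(t)n(t)\,dt,\qquad
n(t)=\frac{3\lambda^2}{2t}-\frac1{t^3}+\frac1{S(t)^3}.
\]
Here $n=O(1/t)$ at both ends. From $tS'\geq S$ and $S\leq te^{\lambda^2t^2/6}$ we get
\[
-\frac{t^4}3\,n'(t)=\frac{t^4S'}{S^4}-1+\frac{\lambda^2t^2}2\geq e^{-\lambda^2t^2/2}-1+\frac{\lambda^2t^2}2\geq0 .
\]
The function $D$ is odd and $2\pi$-periodic. It is nonnegative on $(0,\pi)$, because $\cos(x+t)\leq\cos(x-t)$ there. So $\int_0^tD$ is nonnegative, bounded and $O(t^2)$. An integration by parts gives $\int_0^\infty Dn\,dt\geq0$.
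\end{proof}

\begin{theo}\label{thm:concave}
For a smooth profile, $w$ and $W=L_1v$ are concave on $[0,\pi]$. Moreover, on $(0,\pi)$,
\begin{equation}\label{eq:mono}
\frac w{\sqrt{2E}}\ \text{ is nonincreasing}\qquad\text{and}\qquad\frac E{x(2\pi-x)}\ \text{ is nondecreasing}.
\end{equation}
\end{theo}

\begin{proof}
Since $w''$ is smooth, odd and periodic, $|w''|\lesssim\sin x\lesssim w$ on $[0,\pi]$. Hence $w''\leq Cw$ for some $C>0$. Lemma \ref{lem:improve} gives $\frac34CW-W''\geq0$ on $[0,\pi]$. Applying $L_{r-1}$, which maps $W$ to $w$ and preserves nonnegativity, we obtain $w''\leq\frac34Cw$. By iteration, $w''\leq0$ and $W''\leq0$.

The function $2Ew'-w^2$ vanishes at $0$ and has derivative $2Ew''\leq0$. So it is nonpositive, which is the first part of \eqref{eq:mono}. By concavity and $w(\pi)=0$, the quotient of $w$ and $\pi-x$ is nondecreasing. The same then holds for the quotient of their integrals over $(0,x)$.
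\end{proof}

\section{Nondegeneracy of smooth waves}\label{S:nondeg}

Throughout this section $u$ is a smooth profile and $a=u(0)$. We use $E$ as a variable, with $dE=w\,dx$, and write $\partial=E\,\frac d{dE}$. Given $\tau\in C[0,\pi]$, define
\[
t=\frac{2E}{u^2}=\frac{2E}{2E+a^2},\qquad A=\frac1E\int_0^x\tau\,dE,\qquad M=\frac2{E^2}\int_0^x\tau E\,dE,
\]
as well as $\zeta=\tau-M$ and $B=M-A$. All these functions are bounded, and
\begin{equation}\label{eq:ode}
\partial t=t(1-t),\qquad\partial M=2\zeta,\qquad\partial A=\tau-A=\zeta+B,\qquad\partial B=\zeta-B .
\end{equation}
We first bound the form \eqref{eq:Q} from below, with a constant that depends neither on the wave nor on $r$.

\begin{lem}\label{lem:poincare}
For every $\tau\in C[0,\pi]$ we have $Q(\tau)\geq\frac3{17}\int\zeta^2\,dm$.
\end{lem}

\begin{proof}
Let $\nu$ be a finite measure with positive continuous density on $(0,\pi)$. Write $\nu(x)$ for the mass of $(0,x)$, $\tau_\nu(x)$ for the $\nu$-mean of $\tau$ over $(0,x)$, and $V_\nu(x)=\min_{b\in\R}\int_0^x(\tau-b)^2\,d\nu$. Expanding the squares shows that
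\begin{equation}\label{eq:var}
\nu(x)V_\nu(x)=\iint_{s<y<x}(\tau(s)-\tau(y))^2\,d\nu(s)\,d\nu(y),\qquad dV_\nu=(\tau-\tau_\nu)^2\,d\nu .
\end{equation}
From now on $d\nu=v\sin x\,dx$. By Lemma \ref{lem:z}, Proposition \ref{prop:sphere} applies to $z=v/\sin x$. It shows that the bounded, nonincreasing function $\widetilde Z(x)=\gamma(x)\nu(x)+\int_x^\pi\gamma\,d\nu$ satisfies $4\widetilde Z\geq w/\sin x$, that is, $\widetilde Z\,d\nu\geq\frac14dm$. By Lemma \ref{lem:kernel} a), \eqref{eq:var} and Fubini's theorem,
\begin{equation}\label{eq:QV}
Q(\tau)\geq\frac34\int\gamma\,d(\nu V_\nu)=\frac34\int\widetilde Z\,dV_\nu .
\end{equation}

To estimate $V_\nu$, write $d\nu=\psi_0E\,dE$, where
\[
\psi_0=\frac{\sin x}{uE}=\ell(x)\,\frac{x(2\pi-x)}{uE},\qquad\ell(x)=\frac{\sin x}{x(2\pi-x)} .
\]
The quotient $\psi_0/\ell$ is nonincreasing by \eqref{eq:mono}. Considering $x\leq1$ and $x\geq1$ separately, we see that
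\[
(\log\ell)'=\cot x-\frac1x+\frac1{2\pi-x}\leq-\frac x3+\frac1{2\pi-x}\leq\Big(\frac15-\frac x3\Big)_+ .
\]
The right side has integral $\frac3{50}<\log\frac{17}{16}$. Therefore the nonincreasing function $\psi(x)=\inf_{0<y\leq x}\psi_0(y)$ satisfies $\frac{16}{17}\psi_0\leq\psi\leq\psi_0$.

The second identity in \eqref{eq:var}, used for the measure $E\,dE$, gives
\[
\int_0^y\big[(\tau-b)^2-\zeta^2\big]E\,dE\geq0\qquad\text{for all }b\in\R,\ y\in(0,\pi].
\]
By Lemma \ref{lem:hardy} with the weight $\psi\mathbf 1_{(0,x)}$,
\[
\int_0^x(\tau-b)^2\,d\nu\geq\int_0^x(\tau-b)^2\psi E\,dE\geq\int_0^x\zeta^2\psi E\,dE\geq\frac{16}{17}\int_0^x\zeta^2\,d\nu .
\]
Thus $V_\nu(x)\geq\frac{16}{17}\int_0^x\zeta^2\,d\nu$ for all $x$. Applying Lemma \ref{lem:hardy} again, with the weight $\widetilde Z$, we conclude from \eqref{eq:QV} that
\[
Q(\tau)\geq\frac{12}{17}\int\zeta^2\widetilde Z\,d\nu\geq\frac3{17}\int\zeta^2\,dm .\qedhere
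\]
\end{proof}

The next lemma controls the term of indefinite sign that arises in the linearized equation.

\begin{lem}\label{lem:square}
For every $\tau\in C[0,\pi]$ we have $\int(\zeta^2+3tA\tau)\,dm\geq0$.
\end{lem}

\begin{proof}
Since $dm=(w/\sqrt{2E})\sqrt t\,dE$, Lemma \ref{lem:hardy} and \eqref{eq:mono} reduce the claim to
\[
\int_0^x(\zeta^2+3tA\tau)\sqrt t\,dE\geq0\qquad\text{for all }x .
\]
Put $\mathcal DX=\partial X+\frac{3-t}2X$, so that $\frac d{dE}(\sqrt t\,EX)=\sqrt t\,\mathcal DX$. It suffices to find a bounded, continuous, piecewise $C^1$ function $X\geq0$ with $\zeta^2+3tA\tau\geq\mathcal DX$. We take
\[
X=\begin{cases}X_1+X_2,&t\leq\frac12,\\[2pt] \frac32tA^2,&t\geq\frac12,\end{cases}
\qquad X_1=\tfrac3{10}t(3+4t)A^2,\quad X_2=\tfrac1{10}(1-2t)(5+4t)B^2 .
\]
The two expressions agree at $t=\frac12$. All computations below use \eqref{eq:ode}.

For $t\geq\frac12$ we get $3tA\tau-\mathcal DX=\frac34t(3t-1)A^2\geq0$. For $t\leq\frac12$,
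\begin{align*}
3tA\tau-\mathcal DX_1&=\frac{3t}{20}\Big[\big(5(1-2t)^2+t\big)A^2+8(1-2t)A(\zeta+B)\Big]\\
&\geq-\frac{12t}{25}(\zeta+B)^2\geq-\frac t2(\zeta+B)^2 ,
\end{align*}
and
\[
\zeta^2-\frac t2(\zeta+B)^2-\mathcal DX_2=\frac{2-t}2\,\zeta^2-\frac{5-t-8t^2}5\,\zeta B+\frac{5+t+6t^2-40t^3}{20}\,B^2 .
\]
The symmetric matrix of this quadratic form in $(\zeta,B)$ has a positive first entry and determinant
\[
\frac t{200}\big(5+213t-462t^2+72t^3\big).
\]
The cubic is concave on $[0,\frac12]$ and equals $5$ at both endpoints. So the form is nonnegative, and adding the two inequalities finishes the proof.
\end{proof}

\begin{theo}[Nondegeneracy]\label{thm:nondeg}
Let $u$ be a smooth profile, and let $h\in C(\T)$ be even. If $uh-L_rh$ is constant and $h(0)=0$, then $h=0$.
\end{theo}

\begin{proof}
By bootstrapping, $h$ is smooth. Hence $f=h'/v$ and $\tau=(uh)'/w$ are continuous on $[0,\pi]$. The equation $(uh)'=L_rh'$ says that $\tau=Pf$. Since $h(0)=0$, we have $uh=EA$, and so
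\[
\tau-f=\frac hu=\frac12tA .
\]
Using $0\leq P\leq I$ and then Lemma \ref{lem:square}, we obtain
\begin{equation}\label{eq:chain}
Q(\tau)=\langle P^2(I-P)f,f\rangle\leq\langle(I-P)f,Pf\rangle=-\frac12\int tA\tau\,dm\leq\frac16\int\zeta^2\,dm .
\end{equation}
As $\frac16<\frac3{17}$, Lemma \ref{lem:poincare} forces $\zeta=0$. By \eqref{eq:ode}, $\tau=M$ is then constant, and $A=\tau$. Now \eqref{eq:chain} gives $0\leq-\frac12\tau^2\int t\,dm$. Hence $\tau=0$ and $uh=EA=0$.
\end{proof}

\section{Global bifurcation and proof of the main theorem}\label{S:global}

We first classify the smooth profiles. We then pass to the limit $a\to0$, and finally show that the limit is the only profile vanishing at the origin.

\begin{theo}[The smooth waves]\label{thm:arc}
For each $a\in(0,1)$ there is exactly one profile $u_a$ with $u_a(0)=a$. The map $a\mapsto u_a$ is real analytic into every $H^n(\T)$, and $u_a\to1$ as $a\to1$. Every even solution of \eqref{eq:u} that is sufficiently close to a given $u_a$ in $C(\T)$ belongs to this curve.
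\end{theo}

\begin{proof}
Let $n\geq3$, and define the analytic map $\mathcal F:H^n_{\rm even}(\T)\times(0,\infty)\to H^n_{\rm even}(\T)$ by
\[
\mathcal F(u,a)=\tfrac12u^2-L_ru+(L_ru)(0)-\tfrac12a^2 .
\]
A positive function $u$ satisfies $\mathcal F(u,a)=0$ exactly when it solves \eqref{eq:u} and $u(0)=a$. Any positive continuous solution of \eqref{eq:u} satisfies
\[
u=\big(u(0)^2+2L_ru-2(L_ru)(0)\big)^{1/2}.
\]
Iterating this formula shows that such solutions are smooth, and that among them uniform convergence implies convergence in $H^n$.

At a smooth profile, the derivative $D_u\mathcal F\,h=uh-L_rh+(L_rh)(0)$ is a compact perturbation of an isomorphism. Any $h$ in its kernel satisfies $h(0)=0$, so the derivative is invertible by Theorem \ref{thm:nondeg}. By the analytic implicit function theorem, the nearby even solutions form an analytic curve parametrized by $a$. They are profiles, because the property $u'\gtrsim\sin x$ on $(0,\pi)$ is stable under small even perturbations in $C^2(\T)$.

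Thus $u\mapsto u(0)$ is a local homeomorphism from the set of smooth profiles to $(0,1)$. It is proper, since $\mathcal S\cup\{1\}$ is compact. The number $N$ of profiles with $u(0)=a$ is therefore finite and locally constant in $a$, hence constant on $(0,1)$.

We compute $N$ for $a$ near $1$. By Lemma \ref{lem:basic}, profiles with $u(0)\to1$ converge to $1$ uniformly, hence in $H^n$. So the corresponding waves $(\phi,\mu)$ tend to $(0,1)$. On even functions of zero mean, the linearization $L_r-\mu$ of \eqref{eq:steady} at $\phi=0$ is Fredholm of index zero. For $\mu=1$ its kernel is spanned by $\cos x$, which is not in its range. By the Crandall--Rabinowitz theorem \cite{CR}, the nontrivial even solutions near $(0,1)$ form one smooth curve $(\phi(\e),\mu(\e))$, $\e\neq0$, with $\phi(\e)=\e\cos x+O(\e^2)$ in $H^n$. Testing \eqref{eq:steady} with $\cos x$ gives $\mu(\e)=1+O(\e^2)$. For small $|\e|$ these solutions are single-crest waves exactly when $\e>0$. Since $a=1-\e+O(\e^2)$ is locally invertible as a function of $\e$, we conclude that $N=1$.
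\end{proof}

\begin{prop}\label{prop:limit}
There is a profile $u_0$ with $u_0(0)=0$ and $u_0''<0$ on $(0,2\pi)$. The slope $\kappa_r=u_0'(0+)$ satisfies $0<\kappa_r\leq\frac4\pi\sum_{j\geq0}(2j+1)^{-r}$ if $r>1$, and $\kappa_1=\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:basic}, $u_a$ converges uniformly, along some sequence $a\to0$, to a profile $u_0$ with $u_0(0)=0$. This profile is smooth on $(0,2\pi)$. By \eqref{eq:mono}, the functions $(u_a^2-a^2)^{1/2}=\sqrt{2E_a}$ are concave on $[0,\pi]$, and hence so is $u_0$. Passing to the limit in $F_a'''\leq0$ in the sense of distributions gives $w_0''\leq0$ on $(0,\pi)$. Thus
\[
J=u_0^3u_0''=2F_0w_0'-w_0^2
\]
satisfies $J\leq0$ and $J'=2F_0w_0''\leq0$ on $(0,\pi]$. Suppose that $J(x_0)=0$ for some $x_0\in(0,\pi]$. Then $J=0$ on $(0,x_0)$, so that
\begin{equation}\label{eq:linear}
u_0=cx\quad\text{and}\quad w_0=c^2x\quad\text{on }(0,x_0),\qquad\text{for some }c>0 .
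\end{equation}
If $r>1$, Theorem \ref{thm:concave} and \eqref{eq:G} give, uniformly in $a$,
\[
-w_a''(x)=L_{r-1}(-W_a'')(x)\gtrsim\sin x\int(-W_a'')\sin y\,dy=-\sin x\int u_a\cos y\,dy .
\]
Since $\int u_0\cos y\,dy<0$, we obtain $w_0''<0$ on $(0,\pi)$, contradicting \eqref{eq:linear}. If $r=1$, then $u_0-iw_0\in L^2(\T)$ has no negative Fourier modes. Its Poisson extension to the upper half-plane is thus holomorphic and periodic. By \eqref{eq:linear} and Schwarz reflection this extension is a nonconstant linear function, which is absurd. Hence $u_0''<0$ on $(0,\pi]$, and by symmetry on $(0,2\pi)$.

By concavity, $v_0(x)$ and $u_0(x)/x$ have a common limit $\kappa_r\in(0,\infty]$ as $x\downarrow0$. For a smooth profile, \eqref{eq:mono}, Lemma \ref{lem:z} and Proposition \ref{prop:sphere} give
\[
v^2\leq\frac{w^2}{2E}\leq w'(0)\leq\int\gamma v\sin y\,dy\leq\|v\|_\infty\int\gamma\sin y\,dy .
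\]
If $r>1$, it follows that all $u_a$, and hence $u_0$, have Lipschitz constant at most
\[
\int\gamma\sin y\,dy=\frac2{\pi\Gamma(r)}\int_0^\infty\frac{s^{r-1}}{\sinh s}\,ds=\frac4\pi\sum_{j\geq0}(2j+1)^{-r}.
\]
If $r=1$, then $\gamma(y)\sin y=\pi^{-1}\cot(y/2)$, and Lemma \ref{lem:kernel} a) yields
\[
\frac{u_0(x)v_0(x)}{\sin x}\geq\frac3{4\pi}\int_x^\pi v_0(y)\cot\frac y2\,dy\to\infty\qquad\text{as }x\downarrow0 .
\]
Therefore $\kappa_1=\infty$.
\end{proof}

In the next theorem the competing profile is not assumed to be concave, nor to be a limit of smooth profiles.

\begin{theo}[Uniqueness of the highest wave]\label{thm:unique}
If $u$ is a profile with $u(0)=0$, then $u=u_0$.
\end{theo}

\begin{proof}
By Lemma \ref{lem:basic} we have $u+u_0\lesssim x^{3/8}$ on $(0,\pi)$, and by concavity $v_0\leq u_0/x\lesssim x^{-5/8}$. Hence $(u+u_0)v_0^2$ is integrable. So is $wv_0$, as $w\in L^4$ and $v_0\in L^{4/3}$. By \eqref{eq:uv} and the symmetry of $G_r$,
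\begin{equation}\label{eq:id1}
\int u_0v_0v\,dx=\iint G_r(x,y)v(x)v_0(y)\,dx\,dy=\int uv_0v\,dx<\infty .
\end{equation}
Since $v>0$ on $(0,\pi)$, we also have
\[
2v_0(x)v_0(y)\leq v_0(x)^2\,\frac{v(y)}{v(x)}+v_0(y)^2\,\frac{v(x)}{v(y)} .
\]
Integrating against $G_r$ and using \eqref{eq:uv} for both profiles gives
\begin{equation}\label{eq:id2}
\int u_0v_0^2\,dx\leq\int uv_0^2\,dx .
\end{equation}
Let $h=u-u_0$. By the above, $v_0hh'$ is integrable, and \eqref{eq:id1} and \eqref{eq:id2} show that
\[
\int v_0hh'\,dx=\int hv_0v\,dx-\int hv_0^2\,dx\leq0 .
\]
On the other hand, $v_0(x)=\int_x^\pi|u_0''|\,dy$ and $h(0)=0$. By Fubini's theorem,
\[
\int v_0hh'\,dx=\frac12\int|u_0''|\,h^2\,dy .
\]
As $u_0''<0$, we conclude that $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu_a$ be the mean of $u_a$, and let $\phi_a=\mu_a-u_a$. The classification follows from Lemma \ref{lem:basic}, Theorem \ref{thm:arc}, Proposition \ref{prop:limit} and Theorem \ref{thm:unique}. Every uniform limit point of $u_a$ as $a\to0$ is a profile vanishing at the origin, and so equals $u_0$. By compactness, $u_a\to u_0$. Together with Theorem \ref{thm:arc} this proves (i). Statements (ii) and (iii) are contained in Proposition \ref{prop:limit}.
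\end{proof}

\section{Application to the Burgers--Hilbert equation}\label{S:BH}

Let $\mathcal H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}k$. Since $L_1\partial_x=-\mathcal H$, equation \eqref{eq:fkdv} with $r=1$ reads
\begin{equation}\label{eq:BH}
\eta_t+\eta\eta_x=\mathcal H\eta .
\end{equation}
Castro, C\'ordoba and Zheng \cite{CCZ} gave quantitative bounds on the range of amplitudes for which its branch of smooth traveling waves exists. Theorem \ref{thm:main} describes the whole branch and confirms the behavior suggested by Hunter \cite{H}.

\begin{cor}[Highest wave for the Burgers--Hilbert equation]
The single-crest waves of \eqref{eq:BH} which bifurcate from $(\phi,\mu)=(0,1)$ continue to an analytic arc containing every smooth single-crest wave. This arc converges uniformly to the unique highest wave, which is strictly convex between consecutive crests and has a cusp at each of them.
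\end{cor}

\begin{rem}
The cusped wave constructed in \cite{DG} satisfies $\mu-\phi(x)\sim\pi^{-1}|x|\log(1/|x|)$ as $x\to0$. Monotonicity is not part of the theorem stated there. If that wave is monotone on $(0,\pi)$, then after normalization to zero mean it coincides with $\phi_0$.
\end{rem}

\end{document}
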